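\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\def\R{\mathbb R}\def\N{\mathbb N}\def\Z{\mathbb Z}\def\HH{\mathbb H}
\def\C{\mathbf C}\def\PHI{\mathbf\Phi}\def\L{\mathcal L}
\def\U{\mathcal U}\def\V{\mathcal V}\def\T{\mathcal T}
\def\e{\varepsilon}\def\de{\delta}\def\g{\gamma}\def\s{\sigma}\def\om{\omega}\def\vs{\varsigma}
\def\pa{\partial}\def\Div{{\rm div}\,}\def\dist{{\rm dist}}\def\cc{\subset\subset}
\def\la{\langle}\def\ra{\rangle}\def\q{\mathsf q}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Persistent singularities in anisotropic geometric variational problems}
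\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in high dimension, the singularities of hypersurfaces minimizing an elliptic integrand cannot in general be removed by perturbing the boundary data or the integrand. This happens for smooth, even, translation invariant integrands arbitrarily $C^2$-close to the area, both in the interior and at a free boundary.
\end{abstract}

\maketitle

\section{Introduction}
De Philippis and Maggi \cite{DM} proved that the singular set at the free boundary of a minimizer of an anisotropic surface energy in $\R^n$ is $\mathcal H^{n-3}$-negligible, thus matching the interior theorem of Schoen, Simon and Almgren \cite{SSA}. Singularities do occur as soon as $n\ge4$ \cite{Mo,MY}. Beyond dimension three, smoothness can therefore be expected at best for generic data. Here we show that even this fails, see Theorem \ref{main} below.

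For the area functional, generic smoothness was proved for $n=8$ by Hardt and Simon \cite{HS} and Smale \cite{Sm}, for $n=9,10$ by Chodosh, Mantoulidis and Schulze \cite{CMS}, and for $n=11$ by the same authors with Wang \cite{CMSW}. It is conjectured for hypersurfaces of every dimension, and it is false in higher codimension \cite{Li1}. The fractal singular sets of \cite{Si,Li2} are obtained by tuning the ambient metric, and are not claimed to survive perturbation. To our knowledge, no persistent singularity was known for an elliptic integrand in codimension one.

Our integrands can be taken arbitrarily close to the area in $C^2$, at the price of a large dimension, which we do not estimate. Thus no dimension-free $C^2$ pinching condition on the integrand implies generic smoothness. We prove nothing about the area itself. Nor do we decide the question, raised in \cite{DM}, whether anisotropic singular sets always have dimension at most $n-4$.

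\begin{definition}[Integrands]
An \emph{integrand} is a norm $\Phi$ on $\R^n$ which is smooth away from the origin. It is \emph{$\e$-close to the area} if $\Phi(\nu)-|\nu|$ and its first two derivatives are bounded by $\e$, in operator norm, for $|\nu|=1$. When $\e<1$, such a $\Phi$ is a regular autonomous elliptic integrand in the sense of \cite{DM}. We set $\PHI(E;W)=\int_{W\cap\pa^*E}\Phi(\nu_E)\,d\mathcal H^{n-1}$.
\end{definition}

\begin{definition}[$\e_0$-minimizers]
Let $A\subset\R^n$ be open, let $\HH$ be an open half-space or $\R^n$, and let $\e_0\in[0,1]$. A set $E\subset\HH$ of locally finite perimeter in $A$ is an \emph{$\e_0$-minimizer in $(A,\HH)$} if
\[
\PHI(E;W\cap\HH)\le(1+\e_0)\,\PHI(F;W\cap\HH)
\]
whenever $F\subset\HH$ and $E\Delta F\cc W\cc A$ with $W$ open. If $\e_0=0$ we speak of \emph{minimizers}, and we omit $\HH$ when $\HH=\R^n$. We normalize $E$ so that $\pa E$ is the support of its perimeter. A point of $A\cap{\rm cl}(\HH\cap\pa E)$ is \emph{singular} if in no neighborhood of it this set is a $C^1$-manifold with boundary contained in $\pa\HH$.
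\end{definition}

\begin{remark}\label{quasi}
This class contains the minimizers of every $\Psi(x,\nu)$ uniformly close to $\Phi$ and, if $A$ is bounded, the $(\Lambda,\infty)$-minimizers of \cite{DM} with $\Lambda$ small. The usual comparison arguments (cf.\ \cite[Chapter 21]{Ma}) give uniform density estimates. Hence a sequence of $\e_h$-minimizers in $A$ with $\e_h\to0$ subconverges locally to a minimizer, and the boundaries converge locally in Hausdorff distance.
\end{remark}

\begin{theorem}\label{main}
For every $\e\in(0,1)$ and every sufficiently large even $n$ there are an integrand $\Phi$ on $\R^n$ which is $\e$-close to the area, a minimizer $E_0$ in $B_2$, a half-space $\HH$, and $\e_0>0$ with the following properties.
\begin{itemize}
\item[(i)] Every $\e_0$-minimizer $E$ in $B_1$ with $|(E\Delta E_0)\cap B_1|\le\e_0$ has a singular point in $B_{1/2}$.
\item[(ii)] $E_0\cap\HH$ is a minimizer in $(B_2,\HH)$, and every $\e_0$-minimizer $E$ in $(B_1,\HH)$ with $|(E\Delta E_0)\cap B_1\cap\HH|\le\e_0$ has a singular point on $B_{1/2}\cap\pa\HH$.
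\end{itemize}
\end{theorem}

\begin{corollary}\label{plateau}
With $\Phi$ as above, there are $U_0\subset\pa B_1$ and $\e_1>0$ such that the following holds. Let $U\subset\pa B_1$ satisfy $\mathcal H^{n-1}(U\Delta U_0)\le\e_1$, and let $\Psi$ be continuous with $|\Psi(x,\nu)-\Phi(\nu)|\le\e_1$ for $|\nu|=1$. Then every solution of the Plateau problem
\[
\min_{E\subset B_1}\ \int_{B_1\cap\pa^*E}\Psi(x,\nu_E)\,d\mathcal H^{n-1}+\int_{\pa B_1}|1_E-1_U|\,\Psi(x,x)\,d\mathcal H^{n-1}
\]
has a singular point in $B_{1/2}$.
\end{corollary}

In particular the integrand $\Psi$ and the boundary $\pa U$ may be real analytic.

The proof rests on a family of sets which no minimizer can leave when it is blown up at suitable points. We write the points of $\R^n$ as $\mathbf x=(z,z')$, with $z=(z_1,z_2)\in\R^{N+1}\times\R^{N+1}$ and $z'\in\R^K$, and we set
\[
Q=\tfrac12\big(|z_1|^4-|z_2|^4\big)\,,\qquad E^{\mathbf x,\lambda}=(E-\mathbf x)/\lambda\,.
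\]
Thus $\{Q=0\}$ is a cylinder over a Simons cone. Let $\C$ be a bounded open neighborhood of the origin, and let $\mathcal F$ be an $L^1$-closed family of subsets of $\C$. We call $E$ \emph{trapped} if $E\cap\C\in\mathcal F$. A minimizer $E$ in a neighborhood of ${\rm cl}(\C)$ is \emph{strictly trapped} if every sequence of $\e_h$-minimizers, $\e_h\to0$, converging to $E$ in a neighborhood of ${\rm cl}(\C)$ is eventually trapped.

\begin{proposition}\label{trap}
Given $\e\in(0,1)$ there is an even $K$ such that, for every large $N$, one can find $\C$ and a constant $C$ with the following property. For every small $\de>0$ there are a family $\mathcal F$ and an $O(N+1)^2$-invariant integrand $\Phi$, $\e$-close to the area, such that:
\begin{itemize}
\item[(i)] every trapped set satisfies $\{Q<-C\de\}\subset E\subset\{Q<C\de\}$ in $\C$;
\item[(ii)] for every trapped minimizer $E$ in $\C$ there are $\lambda\in[1/C,1/2]$ and $\mathbf x=(z,z')$ such that $|z|\le C\de$, $\mathbf x+\lambda\C\cc\C$, and $E^{\mathbf x,\lambda}$ is strictly trapped.
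\end{itemize}
\end{proposition}

\begin{proposition}\label{exists}
In the setting of Proposition \ref{trap}, let $\C\subset B_\rho$. There are arbitrarily small $\de$ for which a strictly trapped, $O(N+1)^2$-invariant minimizer in $B_{4\rho}$ exists.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $E_0$ from Proposition \ref{exists}, with $\de$ small, and change scale so that $\rho=1/2$. By Proposition \ref{trap} and compactness, if $\e_0$ is small then every trapped $\e_0$-minimizer in $\C$ has a trapped blow-up $E^{\mathbf x,\lambda}$, with $\mathbf x$ and $\lambda$ as in Proposition \ref{trap}(ii). After decreasing $\e_0$, every $E$ as in (i) is trapped. Being an $\e_0$-minimizer is scale invariant, so we can iterate. We get compactly nested sets $\mathbf x_j+\lambda_j\C$, shrinking to a point $\mathbf x_*\in\pa E$, such that all the sets $E^{\mathbf x_j,\lambda_j}$ are trapped. For $\de$ small, trapped sets have a definite $L^1(\C)$-distance from all half-spaces and all (possibly degenerate) wedges. Hence $\mathbf x_*$ is singular.

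For (ii) let $\pa\HH=\{z_1\cdot e_1=0\}$, and halve $\e_0$. Since $\Phi$ is invariant under reflection in $\pa\HH$, the set $E_0\cap\HH$ is a minimizer in $(B_2,\HH)$, and the even reflection of $E$ is an $\e_0$-minimizer in $B_1$, to which we apply the above. Suppose that a trapped set is symmetric about $\{z_1\cdot e_1=t\}$ with $|t|\le t_0$, where $t_0$ is small and independent of $\de$. Comparing it with its mirror image, Proposition \ref{trap}(i) gives $|t|\le C'\de$. At the next step the plane of symmetry is at distance at most $C(C'+C)\de\le t_0$ from the origin. By induction $\dist(\mathbf x_j,\pa\HH)\le C'\de\lambda_j$, so $\mathbf x_*\in\pa\HH$. At a regular point the reflected set would blow up to a wedge, so $\mathbf x_*$ is singular.
\end{proof}

Section \ref{proofs} contains the proofs of the two propositions and of Corollary \ref{plateau}. The first variation computations near the cylinder are given in the appendix.

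Let us explain the mechanism. A minimizer close to the cylinder is, near the axis $\{z=0\}$, roughly the graph of $\de\,|z|^{-\g}h(z')$ for some $\g>0$. Singularities can occur only where $h$ and $\nabla h$ vanish, and pushing the boundary to one side increases $h$. If Sard's theorem applied to $h$, most pushes would remove all singularities. We make it fail, as in Whitney's example \cite{Wh}. For large $N$ the minimal surface equation becomes parabolic in the time $\tau=-\log|z|$, as in elliptic regularization \cite{Il}, and a $C^2$-small change of the integrand adds to it an arbitrary Hamiltonian. We design a time-periodic Hamiltonian under which a saddle point splits, in each period, into copies of itself at two different heights. A sum of many such saddles has so many descendants that one of them is always at nearly zero height. This covering property is stable, like that of the blenders of \cite{BD}. We then remove the dependence on time by adding variables which act as a clock. Finally, taking $\g>1$ makes the perturbations which break the rotational symmetries decay, up to translations.

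Adapting the integrand to the surface is the approach of \cite{Mo,MY}. The quartic $Q$ comes from \cite{DP}, and barriers were used to exclude concentration at the axis of a cylinder in \cite{Sz}.

\section{Proofs}\label{proofs}
We fix $\g\in(1,1.01)$, close to $1$ in terms of $\e$ only, and we set
\[
\s=1+\g\,,\qquad \s/2<\beta<\g\,,\qquad\la X\ra=(1+|X|^2)^{1/2}\,.
\]
The main parameters will be chosen in the order $\g,T,L,S,m,N,\de$.

We begin with equations of the form
\begin{equation}\label{par}
h_\tau=\Delta h-\s\zeta\cdot\nabla_\zeta h-x\cdot\nabla_xh+\s h+H(\tau,\nabla_xh)\,,
\end{equation}
where $x\in\R^d$, and the variable $\zeta\in\R^2$ may be absent. We call $H(\tau,p)$ \emph{admissible} if it is even and smooth in $p$, piecewise smooth in $\tau$, and $\nabla_pH$ is bounded. Solutions of parabolic equations always have polynomial growth, so that the Cauchy problem is well posed and the maximum principle holds. If $h$ solves \eqref{par}, so does $h(\tau,\zeta,x+e^\tau a)+ce^{\s\tau}$.

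The linearization of \eqref{par} at $h$ is $\phi_\tau=\L\phi+\s\phi$, where $\L$ is the Laplacian plus a drift. Let $P^h_t$ be the evolution operator of $\L$ from time $0$ to time $t$, and put $P^{h,a}_tf=(P^h_tf)(\zeta,x+a)$. These operators are positive and fix the constants. We set
\[
\|f\|=\sup\frac{|f|}{\la(\zeta,x)\ra^{12}}\,,\qquad[f]=\inf_{c\in\R}\|f-c\|\,,\qquad\Theta_0=(1+|\zeta|^2+|x|^{16})^{3/8}\,.
\]
Both weights $\varpi=\la(\zeta,x)\ra^{12}$ and $\varpi=\Theta_0^2$ satisfy $\L\varpi\le-3\varpi+C$, and thus
\begin{equation}\label{lyap}
P^h_t\varpi\le e^{-3t}\varpi+C\,.
\end{equation}
The difference of two solutions solves a linear equation of the same type, with an averaged drift. Hence solutions depend in a Lipschitz way on their initial values in the norm $\|\cdot\|$.

\begin{lemma}\label{lin}
Fix an admissible $H$, a time $t>0$, and bounds for $\|h(0)\|$ and $|a|$. If $\tilde h$ is another solution and $\theta=\|\tilde h(0)-h(0)\|\to0$, then, uniformly,
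\begin{gather*}
\big\|(\tilde h-h)(t,\zeta,x+a)-e^{\s t}P^{h,a}_t(\tilde h(0)-h(0))\big\|\le\big(3e^{(\s-3)t}+o(1)\big)\theta\,,\\
|P^{\tilde h,a}_tf-P^{h,a}_tf|\le\big(3e^{-3t}+o(1)\big)\varpi\qquad\text{whenever }|f|\le\varpi\,.
\end{gather*}
\end{lemma}

\begin{proof}
In both cases we compare solutions of two linear equations with the same initial value, bounded by a weight. Outside a large ball we apply \eqref{lyap} to each of them. By interior estimates their gradients are locally $O(\tau^{-1/2})$, while the difference of the two drifts is locally bounded and tends to zero for $\tau>0$. So the difference of the two solutions vanishes at $\tau=0$ and solves an equation whose source is locally $O(\tau^{-1/2})$ and tends to zero. Every limit of such differences has polynomial growth and solves a homogeneous equation with zero initial value. Thus the difference tends to zero locally uniformly.
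\end{proof}

In the next two lemmas $x\in\R^4$ and $\zeta$ is absent. If $h(\tau,x)$ is smooth and even in $x$, and each $\nabla h(\tau,\cdot)$ is a diffeomorphism of $\R^4$, then $h$ solves \eqref{par} for the Hamiltonian defined by
\begin{equation}\label{design}
H(\tau,\nabla h)=h_\tau-\Delta h+x\cdot\nabla h-\s h\,.
\end{equation}
For $\psi:\R\to\R$ we put $\hat\psi(x)=\psi(x^1)+\psi(x^2)-\psi(x^3)-\psi(x^4)$, and we let $\q=\hat\psi$ for $\psi(t)=t^2/2$. We first construct an attracting saddle.

\begin{lemma}\label{funnel}
Let $\psi_R(0)=0$ and $\psi_R'(t)=t(1+t^2/R^2)^{(\g-1)/2}$. Let $h_*=\hat\psi_R$, and let $H_*$ be given by \eqref{design} for $h=h_*$. Then $H_*$ is admissible, and there are $R,t_0,\theta_0,C_0>0$ with $2C_0\theta_0\le1$ such that the following holds. If $h$ solves \eqref{par} with $H=H_*$ and $\theta=\|h(0)-h_*\|\le\theta_0$, then there are $a,c$ with $|a|,|c|\le C_0\theta$ and
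\[
\|h(t_0,\cdot+a)-c-h_*\|\le\theta/2\,,\qquad[P^{h,a}_{t_0}f]\le\tfrac12e^{-\beta t_0}[f]\quad\text{for every }f\,.
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{design} we find
\[
\pa_iH_*(\nabla h_*)=-\frac{(\g-1)t}{1+\g t^2/R^2}-\frac{\psi_R'''(t)}{\psi_R''(t)}\,,\qquad t=x^i\,.
\]
This is bounded, and has the sign of $-t$. So $H_*$ is admissible, \eqref{lyap} holds for $P^{h_*}_t$ uniformly in $R$, and the drift tends to $-\g x$ locally as $R\to\infty$. For the limit drift and $t\ge1$, Mehler's formula gives $P_tf(x)=\tilde f(e^{-\g t}x)$, where $\tilde f$ is a Gaussian convolution of $f$. We expand $\tilde f$ at the origin and then argue as in Lemma \ref{lin}. For $R$ large, depending on $t_0\ge1$, we obtain
\[
P^{h_*}_{t_0}f=c'+\ell\cdot\nabla h_*+f'\,,\qquad|c'|+e^{\g t_0}|\ell|+e^{2\g t_0}\|f'\|\le C\|f\|\,,
\]
with $C$ independent of $t_0$. Apply this to $f=h(0)-h_*$, and take $a=-e^{\s t_0}\ell$ and $c=e^{\s t_0}c'$. Since $\s<2\g$ and $\beta<\g$, Lemma \ref{lin} gives both claims if we choose $t_0$ large, then $R$ large, and then $\theta_0$ small.
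\end{proof}

The next lemma splits this saddle.

\begin{lemma}\label{split}
There are an admissible $H$ on $[0,4]\times\R^4$ and points $a_\pm$ such that the solution with $h(0)=h_*$ satisfies $\|h(4,\cdot+a_\pm)\mp2e^{4\s}-h_*\|<\theta_0$.
\end{lemma}

\begin{proof}
Let $\lambda=e^{\g-1}$, so that $\lambda^\tau\q$ solves \eqref{par} with $H=0$. We show that each of the following moves can be made with arbitrarily small error in $\|\cdot\|$:
\begin{itemize}
\item[(a)] from $h_*$ to $\q$, in unit time;
\item[(b)] from $\q$, in two units of time, to a function which has a translate close to $\lambda^2\q+2e^{3\s}$ and a translate close to $\lambda^2\q-2e^{3\s}$;
\item[(c)] from $\lambda^2\q$ to $h_*$, in unit time.
\end{itemize}
The lemma then follows from continuous dependence, by choosing (c) first, then (b), then (a).

\emph{Step one}: Let $(\psi_1,\psi_2)$ be $(\psi_R,t^2/2)$ in case (a), and $(\lambda^3t^2/2,\psi_R)$ in case (c). For large $M$ choose a smooth even $\psi$ with $\psi''>0$ such that $\psi=\psi_2$ on $[-M,M]$, $\psi'=\psi_1'$ near infinity, and $|\psi'|\le C\la t\ra^2$ with $C$ independent of $M$. Then $\|\hat\psi-\hat\psi_2\|\to0$ as $M\to\infty$. Apply \eqref{design} to $(1-\tau)\hat\psi_1+\tau\hat\psi$ in case (a), and to $\lambda^{\tau-1}$ times this function in case (c). The resulting Hamiltonian is a sum of functions of the single components $p^i$. For large $|p^i|$ its derivative in $p^i$ is $\pa_iH_*$ in case (a), and $0$ in case (c). So it is admissible.

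\emph{Step two}: For (b) we use orthonormal coordinates $(u,v)\in\R^2\times\R^2$ in which $\q=u\cdot v$. Let $D_\pm\subset\R^2$ be the discs of radius $M$ centered at $u_+=(2M,0)$ and $u_-=(0,2M)$. There is an isotopy $\Psi_t$ of odd diffeomorphisms of $\R^2$, supported in $B_{4M}$, such that $\Psi_0$ is the identity and
\[
|\Psi_1(u)-(u-u_\pm)|\le1/M\qquad\text{on $D_\pm$, outside a set of measure }M^{-2}\,.
\]
Indeed, fill $D_\pm$ up to such a set with finitely many tiny disjoint closed discs. Shrink them, and push them one at a time to distinct nonzero points close to their targets, along arcs avoiding the origin, the other discs and their reflections in the origin. At the same time make the reflected moves.

Let $c=2e^{2\s}/\lambda$, and let $f\in C^\infty_c(B_{4M};[-c,c])$ be even, with $f=\pm c$ on $D_\pm$. Set $g=v\cdot\Psi_1(u)+f(u)$. The function $g(u+u_\pm,v)-\q\mp c$ is bounded by $C|u|\la v\ra$ for $|u|\ge M$. For $|u|<M$ it is bounded by $|v|/M$, except for $u$ in a set of measure $M^{-2}$, where it is bounded by $CM|v|$. Its convolution with a fixed Gaussian $\Gamma$ thus has norm $O(1/M)$. When $H=0$, equation \eqref{par} sends $\lambda g$ in unit time to $\lambda e^\s(\Gamma*g)(\cdot/e)$, for a suitable $\Gamma$. This function is as required in (b).

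It remains to move from $\q$ to a function close to $\lambda g$. Given $\eta>0$, take an even cutoff $\chi(v)$, equal to $1$ on a large ball, with $\la v\ra|\nabla\chi|+\la v\ra^2|\nabla^2\chi|\le\eta$. Set
\[
g^\tau=v\cdot\Psi_{\tau\chi(v)}(u)+\tau\chi(v)f(u)\,,\qquad0\le\tau\le1\,.
\]
Then $g^\tau_{uu}=O(\la v\ra)$, $g^\tau_{vv}=O(\eta/\la v\ra)$, and $g^\tau_{vu}=\nabla\Psi_{\tau\chi}+O(\eta)$. After scaling $u$ by $\la v\ra^{-1/2}$ and $v$ by $\la v\ra^{1/2}$ we see that the Hessian is invertible for small $\eta$. As $g^\tau=\q$ outside a compact set, $\nabla g^\tau$ is a proper local diffeomorphism, hence a diffeomorphism. Applying \eqref{design} to $\lambda^\tau g^\tau$ gives a compactly supported Hamiltonian. Finally $\|g^1-g\|$ is small if the ball is large.
\end{proof}

We now put many saddles together. Given $H_0(\tau,p)$, $p\in\R^4$, we consider
\begin{equation}\label{prod}
v_\tau=\Delta v-\s\zeta\cdot\nabla_\zeta v-x\cdot\nabla_xv+\s v+\sum_{l=1}^LH_0(\tau,\nabla_{x_l}v)\,,\qquad x=(x_1,\dots,x_L)\in(\R^4)^L\,,
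\end{equation}
and the sets
\[
\U_t=\Big\{c+\sum_{l=1}^Lh_l(x_l)+\phi(\zeta,x):\ |c|\le tL\,,\ \|h_l-h_*\|\le t\theta_1\,,\ \|\phi\|\le t\theta_2\Big\}\,.
\]

\begin{lemma}\label{cover}
There are $T$, an admissible $T$-periodic $H_0$, $L\in\N$, $S\in T\N$ with $S\ge10$, and $\theta_1,\theta_2,A>0$ with the following property. For every solution of \eqref{prod} with $v(0)\in\U_1$ there are $a$ and $\ell$ with $|a|,|\ell|\le A$ such that
\begin{equation}\label{back}
v(S,\zeta,x+a)-\ell\cdot\zeta\in\U_{1/2}\,.
\end{equation}
Moreover, whenever $|f|\le\Theta_0^2$,
\begin{equation}\label{osc}
P^{v,a}_Sf=c+f'\qquad\text{with}\quad|c|\le\tfrac1{10}e^{(\g-1)S}\,,\quad|f'|\le\tfrac1{10}e^{-S}\Theta_0^2\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step one}: Let $H_0$ be the Hamiltonian of Lemma \ref{split} on $[0,4]$, and $H_*$ on $[4,T]$, where $T=4+kt_0$. Choose $\theta_1$ so that the conclusion of Lemma \ref{split} holds whenever $\|h(0)-h_*\|\le\theta_1$. Then apply Lemma \ref{funnel} $k$ times. For $k$ large we get, for each such $h$ and each sign, a bounded shift $a_\pm$ and a number $c_\pm\in\pm e^{\s T}[1,3]$ with
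\begin{equation}\label{block}
\|h(T,\cdot+a_\pm)-c_\pm-h_*\|\le\theta_1/4\,,\qquad[P^{h,a_\pm}_Tf]\le e^{-\beta T}[f]\,.
\end{equation}

Fix $L\ge24e^{\s T}$, and let $\bar v$ be the solution with initial value $c+\sum h_l$, where $|c|\le L$. If we choose a sign in each block, then after one period the constant becomes $c'=e^{\s T}c+\sum_lc_{l,\pm}$. We have $c'\ge0$ if all signs are positive, and $c'\le0$ if all are negative. Changing one sign changes $c'$ by at most $6e^{\s T}\le L/4$. So for some choice $|c'|\le L/4$. We repeat this $J$ times, set $S=JT$, and call $a$ the total shift.

\emph{Step two}: Below $C$ may depend on $T$ and $L$, but not on $J$. The recentered evolution operator of $\bar v$ over $j$ periods is a product $P^j=P^j_0\otimes\dots\otimes P^j_L$, where $P_0^j$ is the Mehler operator in $x_0=\zeta$. Let $E_lf=P^J_lf(0)$. By \eqref{block} and a telescoping sum (by Mehler's formula if $l=0$),
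\[
\|P^j_lf-E_lf\|\le Ce^{-\beta jT}\|f\|\,,\qquad0\le j\le J\,.
\]
Expanding the identity as $\bigotimes_l(E_l+({\rm Id}-E_l))$, we write $\phi={\rm const}+\sum_{l=0}^L\phi_l(x_l)+\phi'$. Here $\phi'$ collects the terms with at least two factors ${\rm Id}-E_l$, and all the summands have norm at most $C\|\phi\|$. Therefore $|P^j\phi'|\le Ce^{-2\beta jT}\|\phi\|\prod_l\la x_l\ra^{12}$. Using this in a fixed large ball, and \eqref{lyap} outside it, we find
\[
\|P^{j+1}\phi'\|\le2e^{-3T}\|P^j\phi'\|+Ce^{-2\beta jT}\|\phi\|\,,
\]
whence $\|P^J\phi'\|\le Ce^{-2\beta S}\|\phi\|$. Also, $P^J_0\phi_0$ is affine in $\zeta$ up to an error of norm $Ce^{-2\s S}\|\phi\|$.

By Lemma \ref{lin}, for $\theta_2$ small $(v-\bar v)(S,\zeta,x+a)$ is then the sum of an affine function of $\zeta$, of functions of the single blocks $x_l$, and of a remainder of norm at most $Ce^{(\s-2\beta)S}\theta_2$. We take $J$ so large that this is less than $\theta_2/2$. We then take $\theta_2$ so small that the constant and the block terms can be absorbed in $c$ and $h_l$. This gives \eqref{back}.

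If $|f|\le\Theta_0^2$, we subtract the constant $c=\bigotimes_lE_l\,f$. The same recursion, with the weight $\Theta_0^2$, gives $|c|\le C$ and $|P^Jf-c|\le Ce^{-\beta S}\Theta_0^2$. Since $\beta>1$, Lemma \ref{lin} gives \eqref{osc} for $J$ large and $\theta_2$ small.
\end{proof}

We next remove the dependence on time. Let $m$ be large, $s=\sqrt m$, $K=2m+2+4L$, and
\[
X=(y_1,y_2,x)\in\R^{m+1}\times\R^{m+1}\times\R^{4L}=\R^K\,,\qquad\rho_i=|y_i|\,,\qquad\vs_1=1\,,\quad\vs_2=-1\,.
\]
A function of $X$ is \emph{invariant} if it depends only on $(\rho_1,\rho_2,x)$. Until the end of the proof of Lemma \ref{clock}, $o(1)$ refers to $m\to\infty$ and constants do not depend on $m$.

Set $\kappa=\g^{1/2}-\g^{-1/2}$, $t_*=\g^{-1/2}$, and $b(t)=1/t-t-\kappa$. Let $g$ be the multiple of $(t-t_*)(t+\sqrt\g)^\g$ with $g'(t_*)=1$. Then $g'$ is a multiple of $t(t+\sqrt\g)^{\g-1}$, and for $t>0$
\begin{equation}\label{g}
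bg'+\s g=0\,,\qquad0<g''\le\g g'/t\,,\qquad|g'-1|+|g''-g''(t_*)|\le C|g|^{3/4}\,.
\end{equation}
Choose $V$ with $V/s^{1/5}\to1$ and $2\pi s/V\in T\N$. On the quadrant $\{c_1,c_2>0\}$ use the coordinates $\alpha$ given by $\sqrt{c_i}=5+\alpha_1+\vs_i\alpha_2$. Let $\vartheta$ be the polar angle of $\alpha$, and $\mathcal A=\{1\le|\alpha|\le2\}$. Let $\chi_0$ be a cutoff equal to $1$ near $\mathcal A$ and supported in a slightly larger annulus. Let $\iota$ be smooth, with $\iota=1$ on $[0,4/3]$ and $\iota=-1$ on $[5/3,\infty)$. We set
\begin{equation}\label{ode}
G=\frac{8\chi_0}{g''(t_*)}\Big(\frac{\alpha_1^2-\alpha_2^2}2+V^{-1/2}\alpha_1\alpha_2\,\iota(|\alpha|)\Big)\,,\qquad\dot c_i=\frac Vs\,\vs_i\,g''(t_*)\,c_i\,\pa_iG(c)\,,
\end{equation}
where $\pa_i=\pa/\pa c_i$. In the coordinates $\alpha$ this flow is $\dot\alpha=\frac{Vg''(t_*)}{8s}(\pa_{\alpha_2}G,\pa_{\alpha_1}G)$. Hence on $\mathcal A$ it has angular velocity $(1+o(1))V/s$, and near $\pa\mathcal A$ it points inward with radial speed at least $V^{1/2}/s$.

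Let $H_{0,m}$ be obtained from $H_0$ by mollifying in $\tau$ and cutting off at large $|p|$. We arrange that the $\nabla_pH_{0,m}$ are uniformly bounded, and that $H_{0,m}\to H_0$ so slowly that $|H_{0,m}|+|\pa_\tau H_{0,m}|=o(V)$. Let $n_0$ be smooth, even and convex, with $n_0(t)=|t|$ for $|t|\ge1$. Writing $P=(|\nabla_{y_1}w|,|\nabla_{y_2}w|)$, we define
\[
H(\nabla w)=-\kappa s\sum_i\vs_i\,n_0(P_i)+Vs\,G(P/s)+\chi_0(P/s)\sum_lH_{0,m}\Big(\frac sV\vartheta(P/s),\nabla_{x_l}w\Big)\,.
\]
From now on $H$ denotes this function. It is smooth, even and Lipschitz, and we study
\begin{equation}\label{auto}
w_\tau=\Delta w-X\cdot\nabla w+\s w+H(\nabla w)\,,\qquad\L=\Delta+(\nabla H(\nabla w)-X)\cdot\nabla\,.
\end{equation}
For $c\in\mathcal A$, with $c(t)$ the trajectory of \eqref{ode} starting at $c$, the clock is the approximate solution
\[
w_c=m\sum_i\vs_ic_i\,g(\rho_i/s)-\int_0^\infty e^{-\s t}\Big(VsG(c(t))+g''(t_*)\big(c_1(t)-c_2(t)\big)\Big)dt\,.
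\]
With $c$ we associate coordinates and weights
\[
\zeta_i=s\,g(\rho_i/s)-\frac{\vs_iV}\s\,\pa_iG(c)\,,\qquad\Xi=1+|\zeta|^2+|x|^{16}+|y/2s|^{16}\,,\qquad\Theta=\Xi^{3/8}\,.
\]
We also associate with $c$ the phase $\varphi(c)=\frac sV\vartheta(P/s)$, where $P$ is computed for $w_c$ at $\zeta=0$. Direct differentiation gives
\begin{equation}\label{phase}
\pa_iw_c=\vs_is\,\zeta_i+O(V^2)\,,\qquad|\nabla\varphi|\le Cs/V\,,\qquad\tfrac d{dt}\varphi(c(t))=1+o(1)\,.
\end{equation}

Let $\mathcal K=\{u\in\U_{1/2}:|\nabla u|_\infty\le C_1\Theta_0\}$, where $|\cdot|_\infty$ denotes the largest component. Let $\V_t$ be the set of invariant locally Lipschitz functions $w_c+v$ such that $c\in\mathcal A$, $\dist(\varphi(c),T\Z)\le V^{-1/2}$, and
\begin{equation}\label{V}
|\nabla_{\rho,x}v|_\infty\le tC_1\Theta\,,\qquad\inf_{u\in\mathcal K}\ \sup_{|(\zeta,x)|\le R_1}|v-u|\le t\theta_2/4\,.
\end{equation}
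This set is compact for locally uniform convergence. The first condition in \eqref{V}, near $x=0$ and $\rho_i=st_*$, determines $c$ up to $O(V/s)$. So the weights $\Theta$ given by two representations of the same function agree up to a factor $1+o(1)$.

Given an invariant solution $w$ of \eqref{auto} and nonnegative integers $j=(j_0,j_1,j_2)$, we also consider invariant solutions, vanishing on $\{\rho_i=0\}$ if $j_i>0$, of
\begin{equation}\label{modes}
\phi_\tau=\L\phi+\Big(\s-\g j_0-\sum_i\frac{j_i(j_i+m-1)}{\rho_i^2}\Big)\phi\,.
\end{equation}
If $|j|=j_0+j_1+j_2=1$ there is a special solution $\phi^j$, namely $e^\tau$ if $j_0=1$, and $e^\tau w_{\rho_i}$ if $j_i=1$. We put $\phi^j=0$ if $|j|\ge2$.

\begin{lemma}\label{clock}
There are $C_1$, $R_1$ and $m$ such that, for every solution of \eqref{auto} with $w(0)\in\V_1$, one can find $\tau_1\in[S-1,S+1]$ and $a\in\{0\}\times\R^{4L}$, $|a|\le A$, with the following properties:
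\begin{itemize}
\item[(a)] $w(\tau_1,\cdot+a)\in\V_{1/2}$;
\item[(b)] if $|j|\ge1$ and $\phi$ solves \eqref{modes} with $|\phi(0)|\le\Theta^2$, then $|(\phi-\lambda\phi^j)(\tau_1,\cdot+a)|\le\frac13\Theta'^2$ for some $\lambda\in\R$.
\end{itemize}
Here $\Theta$ and $\Theta'$ are the weights of $w(0)$ and of $w(\tau_1,\cdot+a)$. Moreover $f_0=w_c+\sum_lh_*(x_l)\in\V_1$ for a suitable $c$.
\end{lemma}

\begin{proof}
The last claim holds if $C_1$ is large and $\varphi(c)\in T\Z$. For the rest, it suffices to take any sequence of solutions with $m\to\infty$ and to prove (a) and (b) eventually along a subsequence. We write $w(\tau)=w_{c(\tau)}+v(\tau)$, where $c(\tau)$ solves \eqref{ode}, and we let $\zeta$ and $\Theta$ move with $c(\tau)$. Below $g$ and its derivatives are evaluated at $\rho_i/s$.

\emph{Step one}: We prove that, with $C$ independent of $C_1\ge1$,
\begin{equation}\label{grad}
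|\nabla_{\rho,x}v|_\infty\le C_1\big(e^{-\tau/4}\Theta+Ce^{2\tau}\big)\,,\qquad0\le\tau\le S+1\,.
\end{equation}
For fixed $m$ the maximum principle shows that $\sup|\nabla v|_\infty/\Theta$ grows at a bounded rate. By continuity we may thus assume $|\nabla v|\le C_2\Theta$, with $C_2$ large but independent of $m$. By \eqref{g} and $|g|\le C(|\zeta_i|+V)/s$ we then have
\begin{equation}\label{small}
V\big(|g'-1|+|g''-g''(t_*)|+|P/s-c|\big)\le o(1)\,\Theta\,.
\end{equation}
On invariant functions, the coefficient of $\pa_{\rho_i}$ in $\L$ is
\[
s\,b(\rho_i/s)+\vs_iV\pa_iG(P/s)+o(1)+E_i\,,
\]
where $|E_i|\le3\kappa s$, and $E_i=0$ unless $\vs_iw_{\rho_i}<1$. Where $E_i\ne0$ we have
\begin{equation}\label{bad}
s\,c_i\,g'\le1+|v_{\rho_i}|\,.
\end{equation}
On this set $|E_i|g'\le CC_2\Theta$. Moreover $\Xi\to\infty$ uniformly on it: this follows from \eqref{bad} if $\rho_i\ge st_*/2$, and from $|\zeta_i|\ge s/C$ otherwise. By \eqref{g} and \eqref{small},
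\[
(\L-\pa_\tau)\zeta_i=-\s\zeta_i+o(1)\Theta+E_ig'\,.
\]
Since $|\zeta|\Theta\le\Xi^{7/8}$, we get $(\L-\pa_\tau)|\zeta|^2\le-2\s|\zeta|^2+o(1)\Xi+C$. For $u=|x|^{16}$ and for $u=|y/2s|^{16}$ we have $\L u\le-15u+C$. As $2\s>4$, it follows that $(\L-\pa_\tau)\Xi\le-4\Xi+C$, and by concavity
\begin{equation}\label{lyap2}
(\L-\pa_\tau)\Theta\le-\tfrac32\Theta+C\,,\qquad(\L-\pa_\tau)\Theta^2\le-3\Theta^2+C\,.
\end{equation}

The function $w_{\rho_i}$ is annihilated by $\pa_\tau-\L-\g+m/\rho_i^2$. We apply this operator to $\pa_{\rho_i}w_c=\vs_isc_ig'$, and use $bg''+(\g-t^{-2})g'=0$ and \eqref{ode}. The result is
\[
c_iV\big(g''(t_*)\pa_iG(c)\,g'-\pa_iG(P/s)\,g''\big)+o(1)(1+g'')-\vs_ic_iE_ig''\,.
\]
The first two terms are $o(1)\Theta$ by \eqref{small}. Put $u=v_{\rho_i}$. Where $|u|\ge1$, by \eqref{g} and \eqref{bad} the last term is bounded by $6\kappa\g(s/\rho_i)|u|\le(m/\rho_i^2+9\kappa^2\g^2)|u|$. Hence
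\[
(\pa_\tau-\L)|u|\le1.1\,|u|+o(1)\Theta\qquad\text{where }|u|\ge1\,.
\]
The derivatives of $v$ in $x$ solve $u_\tau=\L u+\g u$, so they satisfy the same inequality. By \eqref{lyap2} the right side of \eqref{grad} is a supersolution, and \eqref{grad} follows.

\emph{Step two}: We pass to the limit on compact sets of $(\zeta,x)$. There $\nabla v$ is bounded, $\rho_i/s=t_*+O(V/s)$, $P_i=sc_ig'+\vs_iv_{\rho_i}$, and $\zeta$ differs by $o(1)$ from a fixed translate of $\rho$. By \eqref{g}, \eqref{ode} and Taylor's formula for $G$, the function $w_{c(\tau)}$ solves \eqref{auto}, with the last term of $H$ omitted, up to an error $O(V^3/s)=o(1)$. The drift acting on $v_{\rho_i}$ is
\[
sb+\vs_iV\pa_iG(c)+o(1)=-\s\zeta_i+o(1)\,.
\]
By \eqref{phase}, $\frac sV\vartheta(P/s)=\varphi(c(\tau))+O(1/V)=\tau+o(1)$ modulo $T$. So a subsequence of $v$ converges to a solution $v_\infty$ of \eqref{prod}. The convergence is locally uniform up to $\tau=0$, and the gradients converge for $\tau>0$. By \eqref{V}, $v_\infty(0)$ and the elements of $\mathcal K$ are bounded by $CC_1\la(\zeta,x)\ra^7$. Hence $v_\infty(0)\in\U_1$ if $R_1$ is large in terms of $C_1$.

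Take $a$ and $\ell$ from Lemma \ref{cover}. Choose $\tau_1\to S$ with $\varphi(c(\tau_1))\in T\Z$, and set $c_i'=c_i(\tau_1)+\vs_i\ell_i/s$. Then $c'\in\mathcal A$, because $\dist(c(\tau_1),\pa\mathcal A)\ge V^{1/2}/(Cs)$. By \eqref{phase}, $\dist(\varphi(c'),T\Z)\le C/V$, and $v'=w(\tau_1,\cdot+a)-w_{c'}$ converges locally in $C^1$ to the function in \eqref{back}.

By \eqref{grad} and $|\nabla(w_{c'}-w_{c(\tau_1)})|\le C\Theta^{1/2}$, we have $|\nabla_{\rho,x}v'|_\infty\le\frac12C_1\Theta'$ on $\{\Theta'\ge R_2\}$, with $R_2$ independent of $C_1$. On $\{\Theta'\le R_2\}$ the gradient of the limit is bounded independently of $C_1$, since $\U_1$ is bounded. So the same inequality holds there if $C_1$ was chosen large. The limit then belongs to $\mathcal K$, and (a) follows.

\emph{Step three}: By \eqref{lyap2}, $|\phi|\le e^{\s\tau}(e^{-3\tau}\Theta^2+C)$. Thus $|\phi(\tau_1,\cdot+a)|\le\frac16\Theta'^2$ outside a fixed compact set of $(\zeta,x)$. On compact sets, $m/\rho_i^2\to\g$ and $\Theta_0^2\le\Theta^2\le1.01\,\Theta_0^2$.

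If $|j|=1$, the argument of Lemma \ref{lin} shows that $\phi(\tau_1,\cdot+a)-e^SP^{v_\infty,a}_S\phi(0)\to0$ locally uniformly. We divide $\phi^j$ by $\vs_isc_i(0)$ if $j_i=1$. Then $\phi^j\to e^\tau$ locally and $\phi^j=O(\Theta)$ everywhere. So (b) follows from \eqref{osc}, with $\lambda$ the constant appearing there.

If $|j|\ge2$, then $|\phi|$ is a subsolution for the potential $\s-\g j_0'-\sum_ij_i'm/\rho_i^2$, where $j'\le j$ and $|j'|=2$. This potential tends to $\s-2\g=1-\g$. On compact sets we get $|\phi(\tau_1,\cdot+a)|\le1.01\,e^{(1-\g)S}P_S^{v_\infty,a}\Theta_0^2+o(1)$, and (b) follows again from \eqref{osc}.
\end{proof}

From now on $m$, $K$ and $H$ are fixed, and constants may depend on them. A triple $(w,\tau_1,a)$ as in Lemma \ref{clock} will be called a \emph{step}. The set of steps is compact, since solutions of \eqref{auto} and \eqref{modes} depend continuously on $w(0)$.

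We turn to the elliptic equation which describes minimizers close to the cylinder. Let $N$ be large. Let $H_N$ be obtained from $H$ by a radial cutoff, with a uniform Lipschitz bound. We let the radius diverge so slowly that $\|H_N\|_{C^2}\le N^{1/10}$. Let $\chi(q)=N^{2/3}\chi_1(N^{-2/3}q)$, where $\chi_1\in C^\infty_c(\R)$ is the identity near $0$. For $w=w(\tau,\om,X)$, $\om\in\mathbf S^N\times\mathbf S^N$, we put $D=\pa_\tau+X\cdot\nabla$ and $q=(D-1)w$, and we consider
\begin{equation}\label{ell}
\mathcal Mw:=\Big(1-\frac D{2N}\Big)\big(q-\chi'(q)H_N(\nabla w)\big)-\g w-\Delta w+\frac{\Div(\chi(q)\nabla H_N(\nabla w))}{2N}-\frac\g N\Delta_\om w=0\,.
\end{equation}
Here $\nabla$, $\Div$ and $\Delta$ act on $X$. In the variables $(\tau,Y)$, where $Y=e^{-\tau}X$, one has $D=\pa_\tau$. The equation is invariant under $\mathsf G=O(N+1)^2\times O(m+1)^2$, and ``invariant'' now refers to $\mathsf G$. It is also preserved by the \emph{rescalings}
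\begin{equation}\label{resc}
w(\tau+t,\om,X+e^\tau a)+e^\tau\,\mathbf e\cdot\om\,,\qquad a\in\R^K\,,\quad\mathbf e\in\R^{2N+2}\,.
\end{equation}
The linearization of \eqref{ell}, and the equation for the difference of two solutions, have the form
\begin{equation}\label{elin}
\Big(1-\frac D{2N}\Big)F=\g\phi+\Div\Big(\mathsf a\nabla\phi-\frac{\mathsf b\,(D-1)\phi}{2N}\Big)+\frac\g N\Delta_\om\phi\,,\qquad F=\mathsf a_0(D-1)\phi-\mathsf b\cdot\nabla\phi\,.
\end{equation}
Here $\mathsf a_0=1+o(N^{-1/2})$, $\mathsf a={\rm Id}+o(1)$ and $|\mathsf b|\le C$, uniformly as $N\to\infty$. For large $N$, \eqref{ell} is the Euler--Lagrange equation of a smooth Lagrangian which is uniformly convex in the gradient, see \eqref{second}. By the De Giorgi--Nash theory, for fixed $N$ locally bounded families of solutions are precompact in $C^\infty_{\rm loc}$.

We need two estimates which are uniform in $N$. Set
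\[
\mu=\min\{e^\tau,e^{-M\tau}\}\,(M^2+|X|^2)^{-M/2}\,,\qquad\|\phi\|_*^2=\int_{\{\tau>0\}}\mu\,\phi^2\,,
\]
where integrals in $\om$ are averages.

\begin{lemma}\label{uniform}
{\rm(i)} Let $w_N$ be invariant solutions of \eqref{ell} on an open set, locally bounded as $N\to\infty$. Then a subsequence converges locally uniformly, together with $\nabla w_N$, to a solution of \eqref{auto}, and $\chi'(q)\to1$ locally in measure.

{\rm(ii)} If $M$ is large, there is $C$ such that for all large $N$ the following holds. If $t\ge1$ and $\phi\in L^2(\mu)$ solves \eqref{elin} in $\{\tau>-t\}$, then
\begin{equation}\label{cacc}
\int_{\{\tau>1-t\}}\mu\Big(\phi^2+|\nabla\phi|^2+\frac{|D\phi|^2+|\nabla_\om\phi|^2}N\Big)\le C\int_{\{-t<\tau<0,\,|X|<M\}}\mu\phi^2+C\int_{\{-t<\tau<1-t\}}\mu\phi^2\,.
\end{equation}
\end{lemma}

\begin{proof}
(i) In the variables $(\tau,Y)$ the leading part of \eqref{ell} is $\pa_\tau-\frac1{2N}\pa_\tau^2-e^{-2\tau}\Delta_Y$. After freezing the coefficient, the Marcinkiewicz multiplier theorem shows that this operator controls
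\[
w_\tau\,,\qquad\nabla^2w\,,\qquad N^{-1/2}\nabla w_\tau\,,\qquad N^{-1}w_{\tau\tau}
\]
in $L^p$, $1<p<\infty$. The constant is independent of $N$, by parabolic scaling. The other terms of \eqref{ell} are bounded by $C(1+|w|+|\nabla w|)$ plus $o(1)$ times these four quantities. The usual localization thus bounds the four quantities in $L^p_{\rm loc}$, and we conclude by the parabolic Sobolev embedding with $p$ large.

(ii) Multiply \eqref{elin} by $\eta^2\mu\phi$, where $\eta(\tau)$ rises from $0$ to $1$ on $(-t,1-t)$, and integrate by parts; cutoffs at infinity are removed using $\phi\in L^2(\mu)$. The second order terms produce a positive multiple of the gradient terms in \eqref{cacc}. The term $\phi\,D\phi$ produces $-\frac12\int\eta^2\phi^2D\mu$. Since $|\nabla\mu|\le\mu$, Young's inequality bounds everything else, for large $N$, by half of the gradient terms, by the last integral in \eqref{cacc}, and by $C'\int\eta^2\mu\phi^2$ with $C'$ independent of $M$. Finally $-D\mu\ge(M/2-1)\mu$ where $\tau>0$ or $|X|\ge M$, and $-D\mu\ge-\mu$ everywhere.
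\end{proof}

As barriers we use
\[
B(Y)=(A_1+|Y|^2)^{5/2}\,,\qquad W=e^{4\tau}B(Y)\,.
\]
For $\tau\ge-1$ we have $DW=4W$ and $|\nabla W|+|\nabla^2W|\le CA_1^{-1/2}W$. Since $\s<4$, we can fix $A_1$, and then $C_3$, so that $|f_0|<C_3B$ and so that for all large $N$ the functions
\begin{align}
&\lambda W+\theta e^{5\tau}\,,&&\lambda\ge1\,,\ \theta\ge0\,,\ \tau\ge-1\,,\label{bar1}\\
&e^{4\tau}f_0(Y)+\big(C_3(e^{4\tau}-1)+\theta e^{4\tau}\big)B(Y)\,,&&\theta\ge0\,,\ \tau\ge0\,,\label{bar2}
\end{align}
satisfy $\mathcal Mw>0$. Changing the sign of all the terms except the one containing $f_0$ gives strict subsolutions.

Let $\mathcal I_N$ be the set of invariant solutions of \eqref{ell} of one of the following two types:
\begin{itemize}
\item[($\alpha$)] $w$ is defined for $\tau>-1$, $|w|\le C_*W$, and on $B_{R_3}$ the function $w(0)$ is within $\theta_3$ of an element of $\V_{1/2}$;
\item[($\beta$)] $w$ is defined for $\tau>0$, and $|w-e^{4\tau}f_0(Y)|\le C_3(e^{4\tau}-1)B(Y)$.
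\end{itemize}

\begin{lemma}\label{sym}
There are $C_*$, $R_3$, $\theta_3$ such that the following holds for large $N$. To each $w\in\mathcal I_N$ one can assign a step $(\bar w,\tau_1,a)$ so that
\[
\mathsf Rw=w(\tau+\tau_1,X+e^\tau a)
\]
satisfies $(\alpha)$ with $C_*/2$ and $\theta_3/2$ in place of $C_*$ and $\theta_3$. Moreover $w-\bar w\to0$ locally uniformly in $\{\tau>0\}$ as $N\to\infty$, uniformly in $w$.
\end{lemma}

\begin{proof}
Let $C_*\ge2C_3+2$. By Lemma \ref{uniform}, any sequence $w_N\in\mathcal I_N$ subconverges to a solution $w$ of \eqref{auto}. We claim that $w(0)\in\V_1$. In case $(\beta)$, $w(0)=f_0$. In case $(\alpha)$, interior estimates in the variables $(\tau,Y)$ bound $w(0)$ in $C^{1,1/2}_{\rm loc}$ and give $|\nabla w(0)|\le CC_*\la X\ra^5$. On the other hand $\Theta\ge\la X\ra^6/C$. So the gradient bound in \eqref{V} holds outside $B_{R_3-1}$ if $R_3$ is large. The rest of \eqref{V} then follows by interpolation if $\theta_3$ is small.

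We assign to each $w\in\mathcal I_N$ a step whose first entry is closest to $w$, in a metric for locally uniform convergence. By the claim the distance tends to zero uniformly. This gives everything except the bound $|\mathsf Rw|\le C_*W/2$. We know that
\begin{equation}\label{far}
|\mathsf Rw|\le C_*e^{4\tau}e^{4\tau_1}B\big(e^{-\tau_1}(Y+a)\big)\,,
\end{equation}
which gives the bound for $|Y|\ge R_4$, with $R_4$ independent of $C_*$. On $\{\tau=-1,\,|Y|\le R_4\}$ the bound holds for large $N$ if $C_*$ was chosen large, because the set of steps is compact and independent of $C_*$. In the remaining half-cylinder we slide the barriers \eqref{bar1} down to $\lambda=C_*/2$, and then let $\theta\to0$.
\end{proof}

It remains to control perturbations which are not invariant. The \emph{translation fields} of $w$ are the solutions $e^\tau(\mathbf e\cdot\om+\mathbf e'\cdot\nabla_yw)$ of the linearized equation. We fix $M$ as in Lemma \ref{uniform}, and so large that $W$ and these fields have finite norm $\|\cdot\|_*$ for $w\in\mathcal I_N$. For the latter we use Caccioppoli's inequality, in which only the constant depends on $N$.

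Given $w\in\mathcal I_N$, we write $\mathsf R^kw=w(\tau+t_k,X+e^\tau a_k)$. Then $t_k\ge9k$ and $e^{-t_k}|a_k|\le A$. We denote by $\phi^{(k)}$ the function obtained from $\phi$ by the same change of variables. Let $Z=\{0<\tau<S+2,\,|X|<R_5\}$, with $R_5=M+2s+Ae^{S+2}$.

\begin{lemma}\label{decay}
For every large $N$ there is $C_N$ with the following property. Let $w$ be of type $(\alpha)$. Let $\phi$ solve the linearization of \eqref{ell} at $w$ in $\{\tau>0\}$, with $\|\phi\|_*\le1$ and zero $\mathsf G$-average. Then for each $k$ there is a translation field $\phi_0$, with coefficients bounded by $C_N$, such that
\begin{equation}\label{dec}
\|(\phi-\phi_0)^{(i)}\|_{L^2(Z)}\le C_N(3/4)^i\,,\qquad0\le i\le k\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $d_i$ be the $L^2(Z)$-distance of $\phi^{(i)}$ from the translation fields of $\mathsf R^iw$. Consecutive windows $Z$ overlap for at least a unit of time. By \eqref{V} and Lemma \ref{uniform}(i), the norm of a translation field on a window, or on such an overlap, is comparable to $N^{-1/2}|\mathbf e|+|\mathbf e'|$, uniformly in $N$. The coefficients are multiplied by $e^{-\tau_1}$ when we go back one step. Hence, if $\phi_0$ realizes $d_k$,
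\begin{equation}\label{chain}
\|(\phi-\phi_0)^{(i)}\|_{L^2(Z)}\le C\sum_{l=i}^ke^{-9(l-i)}d_l\,.
\end{equation}
So it suffices to prove $d_k\le C_N(3/4)^k\|\phi\|_*$. By orthogonality we may assume that $\phi$ is a spherical harmonic in $\om$ times a function of $(\tau,X)$.

Suppose that no such $C_N$ exists, for a sequence $N\to\infty$. Choosing $k$ where $(4/3)^kd_k$ reaches a large new maximum, and normalizing, we find $w$, $\phi$ and $k$ such that
\[
d_k=1\,,\qquad d_i\le(4/3)^{k-i}\quad(i\le k)\,,\qquad\|\phi\|_*\le(4/3)^k\,.
\]
Here $k$ is as large as we like in terms of $N$. Let $\psi=(\phi-\phi_0)^{(k)}$, and apply \eqref{cacc} to $\psi$ with $t=t_k$. The first integral on the right is bounded, by \eqref{chain}. The second is at most $C(N)e^{-t_k}(4/3)^{2k}$, which we may assume tends to zero. Thus the left side of \eqref{cacc} is bounded as $N\to\infty$.

Since $\|\psi\|_{L^2(Z)}=1$, the total degree $j_0$ of the spherical harmonic is bounded, and we may take it constant. We drop the harmonic from the notation. By \eqref{elin}, $D(\psi-F/2N)$ is locally bounded in $L^2_\tau H^{-1}_X$. Moreover $F/N\to0$ and $\nabla\psi$ is bounded in $L^2_{\rm loc}$. By the Aubin--Lions argument, $\psi$ subconverges strongly in $L^2_{\rm loc}(\R\times\R^K)$. By Lemmas \ref{uniform} and \ref{sym}, $\mathsf R^kw$ subconverges to a solution of \eqref{auto} whose past is an infinite chain of steps, with centers in $\{|X|\le A\}$. The limit $\psi$ solves
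\[
\psi_\tau=\L\psi+(\s-\g j_0)\psi\,,
\]
and it has distance $1$ in $L^2(Z)$ from the translation fields.

Applying \eqref{cacc} at the earlier steps as well, and using local parabolic estimates, we get $|\psi|\le Ce^{-\nu\tau}\la X\ra^{M'}$ for $\tau\le0$. Here $M'\ge12$ and $\nu=\log(4/3)/(S-1)$. Outside a large ball, $e^{-\nu\tau}\la X\ra^{12}$ and $e^{-\tau}\la X\ra^{M'}$ are supersolutions. Comparing from time $-t$ and letting $t\to\infty$ improves the bound to $|\psi|\le Ce^{-\nu\tau}\la X\ra^{12}$. So, $i$ steps before time $0$, we have $|\psi|\le C(3/2)^i\Theta^2$.

Expand $\psi$ in spherical harmonics in $y_1$ and $y_2$. The coefficients solve \eqref{modes}, and $|j|\ge1$ because the average vanishes. By Lemma \ref{clock}(b), applied $i$ times, at time $0$ each coefficient is within $C(3/2)^i2^{-i}\Theta^2$ of a multiple of $\phi^j$. Letting $i\to\infty$, we see that $\psi$ is a translation field, a contradiction.
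\end{proof}

We now fix a large $N$. Let $\T_t$ be the set of solutions of \eqref{ell} in $\{\tau>-1\}$, not necessarily invariant, which satisfy $(\alpha)$ with $tC_*$ and $t\theta_3$ (uniformly in $\om$) and
\[
\sup_{\mathsf g\in\mathsf G}\|w\circ\mathsf g-w\|_*\le t\theta_4\,.
\]
This set is compact in $C^\infty_{\rm loc}$.

\begin{lemma}\label{full}
There are $\theta_4>0$ and $C$ such that every $w\in\T_1$ has a rescaling \eqref{resc} in $\T_{3/4}$, with $9\le t\le C$ and $|a|+|\mathbf e|\le C$.
\end{lemma}

\begin{proof}
Fix a large $k$. It suffices to consider a sequence $w_h\in\T_1$ corresponding to values $\theta_4=\eta_h\to0$. A subsequence converges to an invariant $w$ of type $(\alpha)$. The functions $(w_h-w_h\circ\mathsf g)/\eta_h$ have norm at most $1$, and solve linear equations which converge to the linearization at $w$, uniformly in $\mathsf g$. So their averages over $\mathsf g$ subconverge, locally smoothly in $\{\tau>0\}$, to some $\phi$ as in Lemma \ref{decay}. Let $\mathbf e,\mathbf e'$ be the coefficients of $\phi_0$, and set
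\[
\tilde w_h=w_h(\tau,\om,y-\eta_he^\tau\mathbf e',x)-\eta_he^\tau\mathbf e\cdot\om\,.
\]
Then $(\tilde w_h\circ\mathsf g-\tilde w_h)/\eta_h$ solves \eqref{elin}. It converges to $(\phi-\phi_0)\circ\mathsf g-(\phi-\phi_0)$ locally in $\{\tau>0\}$, uniformly in $\mathsf g$. By Caccioppoli's inequality for $w_h$, its $L^2(\mu)$-norm on $\{0<\tau<1\}$ is bounded independently of $h$ and $k$. Hence \eqref{cacc} and \eqref{dec} give
\[
\sup_{\mathsf g}\|\tilde w_h^{(k)}\circ\mathsf g-\tilde w_h^{(k)}\|_*\le\big(C_N'(3/4)^k+o(1)\big)\eta_h\,,
\]
with $C_N'$ independent of $k$. This is less than $3\eta_h/4$ if $k$ was chosen large.

Finally $\tilde w_h^{(k)}\to\mathsf R^kw$ locally uniformly, and $\mathsf R^kw$ satisfies $(\alpha)$ with halved constants. The bound $|\tilde w_h^{(k)}|\le\frac34C_*W$ then follows from the analogue of \eqref{far} and from the barriers \eqref{bar1}, as in Lemma \ref{sym}.
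\end{proof}

We can now define the integrand. Set $\ell=(\g/2N)^{1/2}$. On $\R^n=\R^{2N+2}\times\R^K$ we use the coordinates
\[
r=e^{-\tau}=\frac{|z_1|+|z_2|}{\sqrt2}\,,\qquad\xi=\frac{|z_1|-|z_2|}{\sqrt2}\,,\qquad\om=\Big(\frac{z_1}{|z_1|},\frac{z_2}{|z_2|}\Big)\,,\qquad z'=\ell Y=\ell rX\,,
\]
in which $Q=r\xi(r^2+\xi^2)$. Let $\upsilon\in C^\infty_c([0,1/16))$ be equal to $1$ near $0$. For a unit vector $\nu=(\nu_1,\nu_2,\nu')$ we put $d=(|\nu_1|-|\nu_2|)/\sqrt2$ and
\begin{equation}\label{Phi}
\Phi_0(\nu)=1-\frac{\g-1}{2\g}\,d^2\,\upsilon(d^2+|\nu'|^2)\,,\qquad\Phi_\de(\nu)=\Phi_0(\nu)-\frac{\de^2}\g\,\chi\Big(\frac d\de\Big)H_N\Big(\frac{\ell\nu'}\de\Big)\,.
\end{equation}
We extend both functions by one-homogeneity. They are smooth, even and $\mathsf G$-invariant. The $C^2$-distance of $\Phi_\de$ from the area is at most
\[
C\Big(\g-1+\sup|\chi''H_N|+\ell\sup|\chi'\nabla H_N|+\ell^2\sup|\chi\nabla^2H_N|\Big)+C(N)\,\de\,,
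\]
where $C$ is an absolute constant. The three middle terms tend to zero as $N\to\infty$. So $\Phi=\Phi_\de$ is an integrand which is $\e$-close to the area if $\g$ is close to $1$, $N$ is large and $\de$ is small.

\begin{proof}[Proof of Proposition \ref{trap}]
Since $\|W\|_*<\infty$, there are $\theta_5>0$ and an open set $Z_0\cc\{\tau>-1\}$ with this property: a solution of \eqref{ell} in $\{\tau>-1\}$ with $|w|\le C_*W$, which on $Z_0$ is within $\theta_5$ of an element of $\T_{3/4}$, belongs to $\T_1$. Let $\C=\{r<e,\,|Y|<R\}$. We let $\mathcal F$ consist of the sets $E$ such that, up to null sets,
\begin{equation}\label{F1}
\{Q<-\de C_*B(Y)\}\subset E\subset\{Q<\de C_*B(Y)\}\qquad\text{in }\C\,,
\end{equation}
and, for some $w_E\in\T_{3/4}$,
\begin{equation}\label{F2}
\{\xi<\de r(w_E-\theta_5)\}\subset E\subset\{\xi<\de r(w_E+\theta_5)\}\qquad\text{where }(\tau,\om,X)\in Z_0\,.
\end{equation}
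This family is closed and satisfies (i). By Remark \ref{quasi}, a minimizer is strictly trapped if it satisfies \eqref{F1} and \eqref{F2} with $0.9\,C_*$ and $0.9\,\theta_5$ on neighborhoods of the closures of $\C$ and $Z_0$.

We claim that (ii) holds for all large $R$ and small $\de$. Take trapped minimizers $E_h$ with $R_h\to\infty$ and $\de_h\to0$. By Lemma \ref{app}(iii), away from the axis their boundaries are graphs $\xi=\de_hrw_h$, and $w_h$ subconverges to some $w\in\T_1$. Let $w'\in\T_{3/4}$ be the rescaling of $w$ given by Lemma \ref{full}. This rescaling is induced by a blow-up $E_h'=E_h^{\mathbf x_h,\lambda}$ with $\lambda=e^{-t}$. The $Y$-component of $\mathbf x_h$ is $\lambda a$. Its $z$-component is $O(\de_h)$, and produces in the limit the term $e^\tau\mathbf e\cdot\om$. In particular $\mathbf x_h+\lambda\C\cc\C$, and the graphs describing $\pa E_h'$ converge to $w'$. This gives \eqref{F2} with $0.9\,\theta_5$.

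Next, \eqref{F1} for $E_h$ implies that on $E_h'$
\[
Q\le\de_h\lambda^{-4}\big(C_*B(\lambda Y+\lambda a)+C\big)\,.
\]
The right side is less than $0.9\,\de_hC_*B(Y)$ for $|Y|\ge R_6$, with $R_6$ independent of $h$. Let $r_0$ be given by Lemma \ref{app}(ii) for $\Lambda=0.9\,C_*B$ on $\{|Y|\le R_6+1\}$. The inequality $Q<\de_h\Lambda$ holds on $E_h'\cap\{|z|\ge r_0/2,\,|Y|\le R_6+1\}$ for large $h$, because $w'\le\frac34C_*W$. It extends to $\{|z|\le r_0/2\}$ by Lemma \ref{app}(ii) and Lemma \ref{comp}. The lower inclusion is proved in the same way. Hence $E_h'$ is strictly trapped.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exists}]
Let $\Omega=\{|z|<1,\,|Y|<R'\}$. We minimize $\PHI_\de(\,\cdot\,;{\rm cl}(\Omega))$ among the sets equal to $\{Q<\de f_0(Y)\}$ outside $\Omega$. Unions of solutions are solutions, so there is a largest solution $E_\de$, and it is $\mathsf G$-invariant. By the last assertion of Lemma \ref{app}(ii) and by Lemma \ref{comp}, $Q\le C(R')\de$ on $E_\de\cap\Omega$. Put
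\[
\Lambda_\theta=f_0(Y)+\big(C_3(1-|z|^4)+\theta\big)B(Y)\,.
\]
For $\theta\ge0$ in a bounded range and $\de$ small, the boundaries of the sets $\{Q<\de\Lambda_\theta\}$ have positive $\Phi_\de$-mean curvature in ${\rm cl}(\Omega)$. Near the axis this follows from Lemma \ref{app}(ii), and elsewhere from Lemma \ref{app}(i) and \eqref{bar2}. By Lemma \ref{comp}, $Q\le\de\Lambda_0$ on $E_\de\cap\Omega$. The corresponding lower bound holds as well.

Let $\de\to0$, and let $R'\to\infty$ slowly. By Lemma \ref{app}(iii), along a sequence the graphs describing $\pa E_\de$ converge to a solution $w$ of type $(\beta)$. By Lemma \ref{sym}, $\mathsf R^kw\in\T_{3/4}$ for every $k\ge1$. Fix $k$ with $e^{t_k}>4\rho$. The corresponding blow-ups of $E_\de$ are centered on the axis, and for small $\de$ they are minimizers in $B_{4\rho}$. They are strictly trapped by the argument in the proof of Proposition \ref{trap}.
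\end{proof}

\begin{proof}[Proof of Corollary \ref{plateau}]
Let $U_0$ be the outer trace of $E_0$ on $\pa B_1$. As $\e_1\to0$, solutions of the Plateau problem subconverge in $L^1$ to a solution for $\Phi$ and $U_0$. Extending it by $E_0$ gives a minimizer $E_1$ in $B_2$. By Theorem \ref{main} it suffices to show that $E_1=E_0$.

The singular sets of $E_0$ and $E_1$ are $\mathcal H^{n-3}$-negligible \cite{SSA}. Hence they do not disconnect any connected hypersurface, and each component of either regular set is itself stationary. Testing with a dilation shows that no such component is contained in ${\rm cl}(B_1)$. The two sets agree outside $B_1$, so by unique continuation each component lies in the boundary of the other set. Thus $\pa E_0=\pa E_1$, and $E_0=E_1$.
\end{proof}

\appendix
\section{First variation near the cylinder}
The $\Phi$-mean curvature of the boundary of $\{U<c\}$ is $\Div(\nabla\Phi(\nabla U))$. We use it through the following standard comparison principle.

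\begin{lemma}\label{comp}
Let $E$ minimize $\PHI$, and suppose that $E\cap\{U\le0\}$ is a competitor. If $U$ is $C^2$, with $\nabla U\ne0$ and $\Div(\nabla\Phi(\nabla U))>0$ on the closure of $E\cap\{U>0\}$, then $|E\cap\{U>0\}|=0$.
\end{lemma}

\begin{proof}
We have $\nabla\Phi(\nabla U)\cdot\nu\le\Phi(\nu)$, with equality for $\nu=\nabla U/|\nabla U|$. By the divergence theorem, cutting off $E\cap\{U>0\}$ lowers the energy by at least the integral of $\Div(\nabla\Phi(\nabla U))$ over this set.
\end{proof}

\begin{lemma}\label{app}
Let $\Phi_\de$ be given by \eqref{Phi}, with $\g-1$ below an absolute constant, and with $N$ large and fixed.
\begin{itemize}
\item[(i)] If $w$ is $C^2$, the $\Phi_\de$-mean curvature of the boundary of $\{\xi<\de rw\}$ is $\frac{2N\de}{\g r}(\mathcal Mw+o(1))$ as $\de\to0$. This holds locally uniformly in $\{r>0\}$, and uniformly for $w$ bounded in $C^2$.
\item[(ii)] Let $\Lambda$ be $C^2$ on $\{|z|\le1,\,|Y|\le R\}$ and positive for $z=0$. There is $r_0>0$, depending on $\Lambda$ only through $\|\Lambda\|_{C^2}$ and $\min_{z=0}\Lambda$, such that for all $c\ge0$ and $\de\in(0,1)$ the boundary of $\{Q<\de\Lambda+c\}$ has positive $\Phi_\de$-mean curvature in $\{|z|\le r_0\}$. The same holds for $\{Q<c\}$ in $\{|z|\le1\}$ if $c\ge C\de$. Both statements remain true with $-Q$ in place of $Q$.
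\item[(iii)] Let $E_h$ be minimizers of $\PHI_{\de_h}$, $\de_h\to0$. Suppose that $\{\xi<-C\de_h\}\subset E_h\subset\{\xi<C\de_h\}$ locally in an open subset of $\{r>0\}$. Then, locally and for large $h$, $\pa E_h$ is a graph $\xi=\de_hrw_h$, and $w_h$ subconverges locally uniformly to a smooth solution of \eqref{ell}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In the coordinates $(r,\xi,\om,z')$ the volume element is a multiple of $(r^2-\xi^2)^N$. The unit normal to $\xi=\de rw$ has $d=\de q+O(\de^2)$ and $\ell\nu'=-\de\nabla w+O(\de^2)$. So, up to a constant factor and an additive constant, the energy of the graph is
\begin{equation}\label{second}
\de^2\int r^{2N}\Big(\frac{q^2}{2\g}-\frac{\chi(q)H_N(\nabla w)}\g+\frac{|\nabla w|^2}{2\ell^2}+|\nabla_\om w|^2-Nw^2+O(\de)\Big)dr\,d\om\,dz'\,.
\end{equation}
The remainder is $O(\de)$ together with its derivatives, on bounded sets of $1$-jets. Since $q=-\pa_r(rw)$, $\nabla w=\nabla_Y(rw)$ and $D=-r\pa_r$, the first variation of the main term with respect to $rw$ is $\frac{2N}{\g r}\mathcal Mw$.

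(ii) Write $a=|z_1|>b=|z_2|$. The Euclidean mean curvature of the level sets of $Q$ is
\[
\frac{N(a^2-b^2)}{(a^6+b^6)^{1/2}}-\frac{3a^2b^2(a^4-b^4)}{(a^6+b^6)^{3/2}}\,.
\]
Their normal has $d$ comparable to $(a-b)/|z|$, and thus to $Q/|z|^4$. The field $\nabla(\Phi_0-|\cdot|)(\nabla Q)$ is $O((\g-1)d)$, and it vanishes unless $a$ and $b$ are comparable. Its divergence is therefore $O((\g-1)N(a-b)/|z|^2)$, with absolute constants. Hence the $\Phi_0$-mean curvature of the level sets is at least $Q/|z|^5$.

Now consider $\{Q=\de\Lambda+c\}$ for small $|z|$. There $\de\le CQ\le C|z|^4$. Replacing $Q$ by $Q-\de\Lambda$ changes the normal by $O(\de/|z|^3)$, and the $\Phi_0$-mean curvature by $O(\de/|z|^4)$. So for small $r_0$ this curvature stays positive. Moreover $d/\de\ge1/(Cr_0^4)$ lies outside the support of $\chi$, so that $\Phi_\de=\Phi_0$ near the normal. The latter is also true on $\{Q=c\}\cap\{|z|\le1\}$ when $c\ge C\de$. Finally, $\Phi_0$ is unchanged when $z_1$ and $z_2$ are exchanged.

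(iii) The $\Phi_\de$ are uniformly elliptic and bounded in $C^{1,1}$. We use the $\e$-regularity theorem of \cite{Fi}: a sufficiently flat minimizer of an elliptic $C^{1,1}$ integrand is, in a smaller ball, a $C^{1,\alpha}$-graph, with constants depending only on the dimension, the ellipticity and the $C^{1,1}$ bound. Thus $\pa E_h$ is locally a graph $\xi=\xi_h$ with $\xi_h\to0$ in $C^1$, and $\xi_h$ is smooth.

The second fundamental form of the cylinder is trace-free and acts only on the directions tangent to the two spheres. On these directions $\nabla^2\Phi_{\de_h}(\nu)={\rm Id}+O(\de_h+|\nabla\xi_h|)$, by rotational invariance. Therefore $u_h=\xi_h/\de_h$ satisfies $|a^{ij}\pa_{ij}u_h|\le C(1+|u_h|+|\nabla u_h|)$, with $a^{ij}$ uniformly elliptic. By the Krylov--Safonov estimate, $w_h$ subconverges locally uniformly. By (i) the limit is a viscosity solution of \eqref{ell}. It is smooth, by comparison on small balls with the classical solutions of the Dirichlet problem.
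\end{proof}

\end{document}
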